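\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Chow}{Chow}

\numberwithin{equation}{section}

\title[Submanifolds that do not move]{Submanifolds with very ample normal bundle that do not move}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We embed any projective manifold $Y$ of dimension at least two in a projective manifold so that the normal bundle, twisted by any prescribed line bundle, is globally generated and yet no multiple of $Y$ moves as a cycle. Hartshorne's conjecture on moving multiples thus fails even for very ample normal bundles. In the opposite direction, we prove the conjecture in dimension at least two when the normal bundle is a direct sum of copies of an ample line bundle.
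\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective manifold and let $Y\subsetneq X$ be a connected submanifold of positive dimension, with normal bundle $N=N_{Y/X}$. We say that \emph{a multiple of $Y$ moves} if, for some $m\ge1$, the cycle $mY$ is not an isolated point of the Chow variety of $X$.

Hartshorne \cite[Chapter III, \S4]{Har70} proved that a multiple of $Y$ moves when $Y$ is a divisor with ample normal bundle. He conjectured that, in any codimension, the ampleness of $N$ forces some multiple of $Y$ to move in a large family, which is usually taken to mean a family covering $X$. Fulton and Lazarsfeld \cite{FL82} disproved this with the zero section of an ample rank two bundle on $\PP^2$ constructed by Gieseker \cite{Gie71}. The reason for the failure is linear: that bundle has no non-zero section on any finite cover of $\PP^2$. Campana and Flenner \cite{CF90} showed that no such ample bundle exists on a curve. Later work has concentrated on the numerical class of $Y$, see \cite{Pet08,Ott16,Wu26}. In particular, Voisin \cite{Voi10} found submanifolds with ample and globally generated normal bundle whose class is not big, but these do move in covering families.

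All this leaves open the possibility that ampleness was simply too weak a hypothesis. When $N$ is globally generated, the zero section moves in a family covering the total space of $N$, so the linear obstruction disappears.

\begin{question}\label{Q:main}
Does Hartshorne's conjecture hold when $N$ is ample and globally generated? Does it hold at least when $N$ is very ample?
\end{question}

We know of no previous answer. Our main result is that, in every dimension $n\ge2$, both answers are negative, and remain so however large a margin of positivity is required. Set
\[
r_n=\binom{n+3}{3}+3n\binom{n+3}{4}-1 .
\]

\begin{THM}\label{THM:A}
Let $Y$ be a complex projective manifold of dimension $n\ge2$ and let $L$ be any line bundle on $Y$. For every $r\ge r_n$ there exists a projective manifold $X$ of dimension $n+r$ containing $Y$ such that $N_{Y/X}\otimes L^{-1}$ is globally generated and no multiple of $Y$ moves. Moreover, $Y$ is the only complete subvariety of dimension $n$ in one of its Zariski open neighborhoods.
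\end{THM}

Thus $N$ is a quotient of a direct sum of copies of $L$. For a suitable $L$ it is very ample, is positive in the sense of Griffiths, and generates jets of any given order. For instance, for each $k$ there is a projective manifold of dimension $41$ containing a plane $\PP^2$, with $N(-k)$ globally generated, no multiple of which moves.

Nothing of the kind happens for curves. If $Y$ has genus $g$ and $N$ is a quotient of a sum of copies of a line bundle of degree at least $2g$, then $N$ is globally generated and $H^1(Y,N)=0$. Hence $Y$ itself moves in a covering family, by Kodaira's theorem \cite{Kod62}.

We obtain $X$ as a compactification of the leaf space of a foliation, and we study its subvarieties on the foliated manifold. Falla Luza, Loray and Pereira \cite[Section 3]{FLP} use this technique to produce germs without meromorphic functions. In our case the leaves are affine spaces and the leaf space is algebraic. The foliated manifold is a quadratic hypersurface in a vector bundle over $Y$, chosen so that a degree estimate excludes all its non-zero multisections. The foliation is chosen so that the quotient absorbs the negative part of the normal bundle. Multisections of the quotient are lifted by a vanishing theorem, as in \cite{FL82}.

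Our second result shows that in Theorem~\ref{THM:A} the normal bundle cannot be equal to a sum of copies of an ample $L$, instead of being a quotient of one.

\begin{THM}\label{THM:B}
Let $Y$ be a submanifold of dimension at least two of a projective manifold $X$. If $N_{Y/X}$ is a direct sum of numerically proportional ample line bundles, then a multiple of $Y$ moves. If the summands are all isomorphic, then a multiple of $Y$ moves in a family covering $X$.
\end{THM}

Both proofs use $\dim Y\ge2$ in an essential way, and we do not settle Hartshorne's original conjecture for curves, for which see \cite{Ott16}. We have not tried to minimize $r_n$, and we do not know the answer to Question~\ref{Q:main} in small codimension, for instance for surfaces in fourfolds.

\section{Multisections}

\subsection{Conventions}
We work over $\C$. Varieties are reduced and irreducible, and manifolds are smooth varieties. We identify a vector bundle with its total space and its base with the zero section. Tensor powers of a line bundle $L$ are written $L^k$, and direct sums $L^{\oplus k}$. We denote by $\Chow(X)$ the disjoint union, over all degrees, of the Chow varieties of effective cycles of dimension $\dim Y$ on $X$, see \cite[Chapter I]{Kol96}.

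\subsection{Multisections and cycles}
Let $E$ be a vector bundle on a projective manifold $Y$ of dimension $n$, and let $Z\subset E$ be a closed subvariety containing $Y$. A \emph{multisection} of $Z$ consists of a normal projective variety $Y'$, a finite surjective morphism $f:Y'\to Y$, and a section of $f^*E$ with values in $Z$. It is \emph{zero} if this section is zero.

\begin{lemma}\label{L:isolated}
If every multisection of $Z$ is zero, then $Y$ is the only complete subvariety of dimension $n$ in $Z$. If $X$ is a projective variety containing $Z$ as a Zariski open subset, then $mY$ is an isolated point of $\Chow(X)$ for every $m\ge1$.
\end{lemma}

\begin{proof}
Let $V\subset Z$ be a complete subvariety of dimension $n$. The projection $V\to Y$ is proper and affine, hence finite, and it is surjective for dimension reasons. The normalization of $V$ is therefore a multisection, so $V=Y$.

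Since $X\setminus Z$ is projective, the cycles supported in $Z$ form an open subset of $\Chow(X)$. All of them are multiples of $Y$, and only one has the degree of $mY$.
\end{proof}

\subsection{Lifting to the foliated manifold}
We need the following case of Mumford's vanishing theorem \cite[Theorem 2]{Mum67}.

\begin{thm}\label{T:Mumford}
If $A$ is an ample line bundle on a normal complex projective variety $Y'$ of dimension at least two, then $H^1(Y',A^{-1})=0$.
\end{thm}

A subbundle $K\subset\widetilde E$ acts on $\widetilde E$ by fiberwise translations. Its orbits are the leaves of a foliation with leaf space $E=\widetilde E/K$. The next lemma is the mechanism behind the example of \cite{FL82}.

\begin{lemma}\label{L:lift}
Assume that $\dim Y\ge2$ and that $K$ is a direct sum of duals of ample line bundles. Let $X^\circ\subset E$ be a closed subvariety containing $Y$, and let $Z\subset\widetilde E$ be its preimage. If every multisection of $Z$ is zero, then so is every multisection of $X^\circ$.
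\end{lemma}

\begin{proof}
For $f:Y'\to Y$ finite and surjective with $Y'$ normal, Theorem~\ref{T:Mumford} gives $H^1(Y',f^*K)=0$. Hence every section of $f^*E$ lifts to $f^*\widetilde E$. A lift of a section with values in $X^\circ$ takes its values in $Z$.
\end{proof}

\subsection{Relations with coefficients of small degree}
Linearly independent forms, evaluated on sections of high degree, stay independent over sections of small degree. What matters for us is that the bound below does not depend on the variety. The proof is the Galois descent argument commonly used to show that semistability is preserved by finite covers, compare \cite[Lemma 3.2.2]{HL}.

\begin{lemma}\label{L:independence}
Let $A$ be an ample line bundle on a normal projective variety $Y'$ of dimension $n\ge1$. Let $z_0,\dots,z_n\in H^0(Y',A^a)$ be sections without common zeros, and let $m_1,\dots,m_\rho$ be linearly independent forms of the same degree in $n+1$ variables. Assume that $a\ge2\rho$. If $\sigma_1,\dots,\sigma_\rho\in H^0(Y',A^2)$ satisfy
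\[
\sum_{i=1}^{\rho}\sigma_i\,m_i(z_0,\dots,z_n)=0,
\]
then $\sigma_1=\dots=\sigma_\rho=0$.
\end{lemma}

\begin{proof}
The morphism $h=[z_0:\dots:z_n]:Y'\to\PP^n$ is finite and surjective, and $h^*\OO(1)=A^a$. After replacing $Y'$ by its normalization in a Galois closure of $\C(Y')/\C(\PP^n)$, we may assume that $h$ is Galois, with group $G$. For $g\in G$ we have $(g^*A)^a\simeq A^a$, so $g^*A$ is numerically equivalent to $A$.

Suppose that $\sigma=(\sigma_1,\dots,\sigma_\rho)$ is not zero. Each conjugate $g^*\sigma$ determines a line in $\C(Y')^\rho$. Let $\Pi$ be the span of these lines and let $s=\dim\Pi$. The ratios $h^*(m_i/m_1)$ are $G$-invariant, so $\Pi$ lies in the hyperplane
\begin{equation}\label{E:hyperplane}
\sum_i \xi_i\,h^*(m_i/m_1)=0 .
\end{equation}
In particular $1\le s<\rho$. Choose $g_1,\dots,g_s\in G$ such that
\[
\omega=g_1^*\sigma\wedge\dots\wedge g_s^*\sigma\neq0 .
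\]
The components $\omega_I$ of $\omega$ are Pl\"ucker coordinates of $\Pi$. They are sections of $B=\bigotimes_j g_j^*A^2$, a line bundle numerically equivalent to $A^{2s}$.

Since $\Pi$ is stable under $G$, the ratios of the $\omega_I$ are rational functions on $\PP^n$. Hence there are forms $P_I$ of a common degree $\delta\ge0$ and without common factor, and a non-zero rational section $\eta$ of $B\otimes A^{-a\delta}$, such that $\omega_I=\eta\,h^*P_I$ for all $I$. As $h$ is finite, the common zeros of the $h^*P_I$ have codimension at least two. The section $\eta$ is regular away from them, hence everywhere by normality. Intersecting its divisor with $A^{n-1}$ gives $a\delta\le2s<2\rho$, so $\delta=0$.

The Pl\"ucker coordinates of $\Pi$ are thus proportional to constants, and $\Pi$ is spanned by vectors of $\C^\rho$. By \eqref{E:hyperplane}, a non-zero such vector is a linear relation among the $m_i$, a contradiction.
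\end{proof}

\section{Construction}

This section is devoted to Theorem~\ref{THM:A}. If $L'$ is very ample and $L'\otimes L^{-1}$ is globally generated, the statement for $L'$ implies the statement for $L$. We therefore assume that $L$ is very ample.

\subsection{Numerical data}
Let $T_0,\dots,T_n$ be indeterminates. Throughout, $\alpha$ and $\beta$ denote multi-indices in $\mathbb N^{n+1}$ with $|\alpha|=2$ and $|\beta|=3$. The number of cubic monomials $T^\beta$ is $b=\binom{n+3}{3}$. A \emph{linear syzygy} is a collection $\tau=(\tau_\beta)$ of linear forms such that $\sum_\beta\tau_\beta(T)\,T^\beta=0$. Linear syzygies form a vector space of dimension
\[
t=(n+1)\binom{n+3}{3}-\binom{n+4}{4}=3\binom{n+3}{4},
\]
and we fix a basis $\tau^1,\dots,\tau^t$. Note that $r_n=b-1+nt$. Given $r\ge r_n$, put
\[
e=r-r_n,\qquad k=nt+e,\qquad \rho=b+k\binom{n+2}{2},\qquad a=2\rho,\qquad d=a(k+1).
\]
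Choose $y_0,\dots,y_n\in H^0(Y,L)$ without common zeros. None of them vanishes identically, because $\dim Y=n$. Set
\[
z_i=y_i^{a}\in H^0(Y,L^a),\qquad x_i=z_i^{k+1}\in H^0(Y,L^d),
\]
and, for $1\le j\le k$,
\[
g_j=y_0^{aj-1}\,y_1^{a(k+1-j)}\in H^0(Y,L^{d-1}),\qquad\text{so that}\quad y_0g_j=z_0^{j}z_1^{k+1-j}.
\]

\subsection{A hypersurface without multisections}
Consider the vector bundle
\[
\widetilde E=L^{\oplus b}\oplus L^{\oplus(n+1)t}\oplus L^{\oplus e},
\]
with $L$-valued fiber coordinates
\[
w=(w_\beta),\qquad v=(v_{p,i})_{1\le p\le t,\ 0\le i\le n},\qquad u=(u_l)_{1\le l\le e}.
\]
Let $\lambda_1,\dots,\lambda_k:\widetilde E\to L^{d+1}$ be the following linear maps, taken in any order:
\begin{equation}\label{E:lambda}
x_0v_{p,i}-x_iv_{p,0}\quad(1\le p\le t,\ 1\le i\le n),\qquad\quad x_0u_l\quad(1\le l\le e).
\end{equation}
Define $Z\subset\widetilde E$ by the equation
\begin{equation}\label{E:Z}
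\sum_\beta x^\beta w_\beta=\sum_{j=1}^k g_j\,\lambda_j(v,u)^2 ,
\end{equation}
both sides of which take values in $L^{3d+1}$.

The left-hand side is a surjection $L^{\oplus b}\to L^{3d+1}$, since the $x_i$ have no common zeros. Let $F$ be its kernel. The projection to the coordinates $(v,u)$ makes $Z$ an affine bundle of rank $b-1$ over $L^{\oplus((n+1)t+e)}$. Hence $Z$ is a manifold containing $Y$, and
\begin{equation}\label{E:normalZ}
N_{Y/Z}=F\oplus L^{\oplus((n+1)t+e)} .
\end{equation}

\begin{prop}\label{P:no multisection}
Every multisection of $Z$ is zero.
\end{prop}

\begin{proof}
Let $f:Y'\to Y$ be finite and surjective with $Y'$ normal, and put $A=f^*L$. We omit $f^*$ from the notation. Let $w_\beta,v_{p,i},u_l\in H^0(Y',A)$ satisfy \eqref{E:Z}.

By \eqref{E:lambda}, each $\lambda_j(v,u)$ is a linear combination of $x_0,\dots,x_n$ with coefficients in $H^0(Y',A)$. Therefore
\[
\lambda_j(v,u)^2=\sum_\alpha c_{j,\alpha}\,x^\alpha,\qquad c_{j,\alpha}\in H^0(Y',A^2).
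\]
Multiplying \eqref{E:Z} by $y_0$, we get
\[
\sum_\beta (y_0w_\beta)\,z^{(k+1)\beta}-\sum_{j,\alpha}c_{j,\alpha}\,z_0^{j}z_1^{k+1-j}z^{(k+1)\alpha}=0 .
\]
This is a relation with coefficients in $H^0(Y',A^2)$ among $\rho$ monomials of degree $3(k+1)$ in $z_0,\dots,z_n$. The monomials are pairwise distinct. Indeed, the exponent of $z_0$ is congruent modulo $k+1$ to $0$ in the first sum and to $j\in\{1,\dots,k\}$ in the second, and once this residue is known the monomial determines $\beta$ or $\alpha$. By Lemma~\ref{L:independence}, all the coefficients vanish. Thus $w=0$ and $\lambda_j(v,u)=0$ for every $j$.

It follows from \eqref{E:lambda} that $u=0$ and that $v_{p,i}=\kappa_px_i$ for all $p$ and $i$, where $\kappa_p=v_{p,0}/x_0$ is a rational section of $A^{1-d}$. This section is regular wherever some $x_i$ does not vanish, that is, everywhere. Since $A$ is ample and $d>1$, it is zero. Hence $v=0$.
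\end{proof}

\subsection{The foliation and its leaf space}
The summand $F$ in \eqref{E:normalZ} is far from positive. We remove it by passing to a quotient. Let $K=(L^{1-d})^{\oplus t}$, and map $K$ to $\widetilde E$ by sending $(\kappa_1,\dots,\kappa_t)$ to
\begin{equation}\label{E:K}
w_\beta=\sum_{p=1}^t\kappa_p\,\tau^p_\beta(x),\qquad v_{p,i}=\kappa_px_i,\qquad u=0 .
\end{equation}
The $v$-component is injective on every fiber, so $K$ is a subbundle of $\widetilde E$.

\begin{lemma}\label{L:K}
Translations by $K$ preserve both sides of \eqref{E:Z}. Moreover, the $w$-component of \eqref{E:K} maps $K$ onto $F$.
\end{lemma}

\begin{proof}
The maps \eqref{E:lambda} vanish on $K$. So does the left-hand side of \eqref{E:Z}, because the $\tau^p$ are syzygies. This proves the first claim and shows that the $w$-component takes values in $F$.

Fix a point of $Y$, trivialize $L$ there, and choose $h$ such that $x_h\neq0$ at that point. Write $[T^\beta]$ for the standard basis of the fiber $\C^b$ of $L^{\oplus b}$. For all $i$ and $\alpha$, the identity $T_h\cdot T_iT^\alpha-T_i\cdot T_hT^\alpha=0$ is a linear syzygy. So the image of $K$ contains the vectors
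\[
x_h\,[T_iT^\alpha]-x_i\,[T_hT^\alpha].
\]
Modulo these vectors, every $[T^\beta]$ is a multiple of $[T_h^3]$. The image of $K$ thus has codimension at most one in $\C^b$, and therefore equals the fiber of $F$.
\end{proof}

By Lemma~\ref{L:K}, equation \eqref{E:Z} descends to $E=\widetilde E/K$. It defines a closed subscheme $X^\circ\subset E$ whose preimage in $\widetilde E$ is $Z$. In other words, $X^\circ$ is the leaf space of the foliation of $Z$ by the orbits of $K$.

\begin{prop}\label{P:leaf space}
The leaf space $X^\circ$ is a quasi-projective manifold of dimension $n+r$ containing $Y$, and $N_{Y/X^\circ}$ is a quotient of $L^{\oplus((n+1)t+e)}$.
\end{prop}

\begin{proof}
The morphism $Z\to X^\circ$ is smooth and surjective, with fibers of dimension $t$. Since $Z$ is a manifold, so is $X^\circ$, and
\[
\dim X^\circ=n+(b-1)+(n+1)t+e-t=n+r .
\]
The normal bundle of $Y$ in $X^\circ$ is the kernel of the linear part of the equation on $E$. By \eqref{E:normalZ},
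\[
N_{Y/X^\circ}=\bigl(F\oplus L^{\oplus((n+1)t+e)}\bigr)\big/K .
\]
As $K$ projects onto $F$, the second summand surjects onto this quotient.
\end{proof}

\subsection{Proof of Theorem \ref{THM:A}}
By Hironaka's theorem \cite{Hir64}, there is a projective manifold $X$ containing $X^\circ$ as a Zariski open subset. Proposition~\ref{P:leaf space} shows that $\dim X=n+r$ and that $N_{Y/X}\otimes L^{-1}$ is globally generated.

The bundle $K$ is a direct sum of duals of ample line bundles, and $n\ge2$. By Proposition~\ref{P:no multisection} and Lemma~\ref{L:lift}, every multisection of $X^\circ$ is zero. Lemma~\ref{L:isolated} now shows that $Y$ is the only complete subvariety of dimension $n$ in $X^\circ$, and that no multiple of $Y$ moves in $X$. \qed

\begin{remark}
The hypothesis $n\ge2$ was used only through Lemma~\ref{L:lift}.
\end{remark}

\begin{remark}
Intermediate behaviors also occur. Replace $X^\circ$ by $X^\circ\times_YL^{\oplus\ell}$, whose normal bundle along $Y$ is again a quotient of a sum of copies of $L$. Its complete subvarieties of dimension $n$ lie in the submanifold $L^{\oplus\ell}$, which is covered by sections. So the irreducible families through the multiples of $Y$ sweep out a subvariety of dimension exactly $n+\ell$.
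\end{remark}

\section{Mobility}

We now prove Theorem~\ref{THM:B}. Here $X$ is any projective manifold, and $Y\subset X$ is a submanifold of dimension $n$ and codimension $r$, with ideal sheaf $\I$ and normal bundle $N$. The plan is to place $Y$ inside subvarieties of dimension $n+1$ in which it is a divisor with ample normal bundle.

\subsection{Extending a normal direction}
The first step is the familiar construction of primitive multiple structures, compare \cite{BF86}.

\begin{lemma}\label{L:formal}
Let $L\subset N$ be a line subbundle such that $H^1(Y,(N/L)\otimes L^{-k})=0$ for every $k\ge2$. Then the completion of $X$ along $Y$ has a smooth formal subscheme $\Sigma\supset Y$ of dimension $n+1$ with $N_{Y/\Sigma}=L$.
\end{lemma}

\begin{proof}
Cover $Y$ by affine open subsets of $X$ on each of which $\I$ has generators $f_1,\dots,f_{r-1},\xi$ such that the classes of the $f_i$ form a basis of $(N/L)^*\subset\I/\I^2$. We construct ideal sheaves $\J_k\supset\I^k$, for $k\ge2$, which have the form $(f_1,\dots,f_{r-1},\xi^k)$ on these open sets for suitable such generators. For $\J_2$ take the preimage of $(N/L)^*$ in $\I$.

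Suppose that $\J_k$ has been constructed. It is locally generated by a regular sequence, so $\J_k/\I\J_k$ is a locally free $\OO_Y$-module with local basis $f_1,\dots,f_{r-1},\xi^k$. The inclusions $\I^k\subset\J_k\subset\I$ induce an exact sequence
\[
0\longrightarrow L^{-k}\longrightarrow\J_k/\I\J_k\longrightarrow(N/L)^*\longrightarrow0,
\]
in which the first term is locally generated by $\xi^k$. The sequence splits by hypothesis. Let $\J_{k+1}\subset\J_k$ be the preimage of a complement of $L^{-k}$. On each open set of the cover there are functions $a_i$ such that
\[
\J_{k+1}=(f_1+a_1\xi^k,\dots,f_{r-1}+a_{r-1}\xi^k,\ \xi^{k+1}),
\]
which completes the induction.

The successive choices of each $f_i$ converge in the $\I$-adic topology, without changing modulo $\I^2$. Their limits are local equations for $\Sigma$, whose structure sheaf is $\varprojlim\OO_X/\J_k$.
\end{proof}

\subsection{From formal subschemes to moving cycles}
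The dimension count in the next proof goes back to Hartshorne \cite{Har68}, see also Bost \cite[Theorem 3.5]{Bos01} and Bogomolov--McQuillan \cite{BM16}. The last step is the divisor case of the conjecture \cite[Chapter III, \S4]{Har70}.

\begin{prop}\label{P:move}
Let $\Sigma\supset Y$ be a smooth formal subscheme of dimension $n+1$ of the completion of $X$ along $Y$, and assume that $L=N_{Y/\Sigma}$ is ample. Then the Zariski closure $\overline\Sigma$ of $\Sigma$ has dimension $n+1$. Moreover, there is a morphism $\PP^1\to\Chow(X)$ whose image contains a multiple of $Y$ and whose cycles sweep out $\overline\Sigma$.
\end{prop}

\begin{proof}
For an affine open subset $U\subset X$ meeting $Y$, the ring $\OO_\Sigma(U)$ is a regular domain. The kernels of the maps $\OO_X(U)\to\OO_\Sigma(U)$ are compatible prime ideals, and they define the variety $\overline\Sigma$. Thus $\OO_{\overline\Sigma}(U)\subset\OO_\Sigma(U)$, and $\dim\overline\Sigma\ge n+1$.

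Let $H$ be an ample line bundle on $X$. Filtering sections by their order along $Y$ on $\Sigma$, we get
\[
h^0(\overline\Sigma,H^D)\le\sum_{k\ge0}h^0(Y,H^D\otimes L^{-k}).
\]
As $L$ is ample, there is a constant $c$ such that the terms with $k>cD$ vanish. Choose $k_0\ge0$ such that $H^{k_0}\otimes L$ has a non-zero section on $Y$. Each remaining term is then at most $h^0(Y,H^{D+kk_0})=O(D^n)$. Hence $h^0(\overline\Sigma,H^D)=O(D^{n+1})$ and $\dim\overline\Sigma=n+1$.

Let $\nu:S\to\overline\Sigma$ be the normalization. The rings $\OO_\Sigma(U)$ are integrally closed, so the inclusion of $\Sigma$ in $\overline\Sigma$ lifts to $S$, and the lift embeds $Y$ in $S$. For $y\in Y$, the map $\widehat\OO_{S,y}\to\widehat\OO_{\Sigma,y}$ is surjective. Its source is a domain, since normal varieties are analytically irreducible \cite{Zar48}, and both rings have dimension $n+1$. So it is an isomorphism. Therefore $S$ is smooth along $Y$, and $Y$ is a Cartier divisor on $S$ with normal bundle $L$.

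For $m\gg0$ we have $H^1(Y,L^m)=0$, so the maps
\[
H^1(S,\OO_S((m-1)Y))\longrightarrow H^1(S,\OO_S(mY))
\]
are surjective. These spaces are finite dimensional, so the maps are eventually bijective. For such $m$, the restriction $H^0(S,\OO_S(mY))\to H^0(Y,L^m)$ is surjective, and $mY$ belongs to a pencil of divisors on $S$. The push-forward of this pencil by $\nu$ is the required family.
\end{proof}

\subsection{Proof of Theorem \ref{THM:B}}
Write $N=L_1\oplus\dots\oplus L_r$, with the $L_i$ ample and numerically proportional, and let $L=L_1$ be a summand of maximal degree. For $k\ge2$ and any $i$, the line bundle $L^k\otimes L_i^{-1}$ is ample. Since $n\ge2$, Kodaira vanishing gives $H^1(Y,L_i\otimes L^{-k})=0$. Lemma~\ref{L:formal} and Proposition~\ref{P:move} show that a multiple of $Y$ moves.

Assume now that $N=L\otimes\C^r$. The same argument applies to the subbundle $L\otimes\ell$, for every line $\ell\in\PP^{r-1}$. It produces a formal subscheme $\Sigma_\ell$ and an irreducible component $\T_\ell$ of $\Chow(X)$ which contains a multiple of $Y$ and whose cycles cover $\overline\Sigma_\ell$.

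Let $\T$ be an irreducible component of $\Chow(X)$ whose cycles sweep out a proper closed subset $X_\T\subset X$. On an affine open set meeting $Y$, choose a non-zero function $\varphi$ vanishing on $X_\T$, and let $\mu$ be its order along $Y$. The initial form of $\varphi$ is a non-zero local section of $\Sym^\mu N^*$. Fix a point $y\in Y$ at which it does not vanish. If $\T_\ell=\T$, then $\varphi$ vanishes on $\Sigma_\ell$, so the initial form at $y$ vanishes on the line $L_y\otimes\ell$. The lines $\ell$ with $\T_\ell=\T$ therefore lie in a proper algebraic subset of $\PP^{r-1}$.

Now $\Chow(X)$ has countably many irreducible components, and $\PP^{r-1}$ is not a countable union of proper algebraic subsets. Hence the cycles of some $\T_\ell$ cover $X$. \qed

\begin{remark}
In the examples of Theorem~\ref{THM:A} with $L$ ample, a general section of $N\otimes L^{-1}$ vanishes nowhere, because $r>n$. So $N$ has many subbundles isomorphic to $L$. By Proposition~\ref{P:move}, none of them is the normal bundle of $Y$ in a smooth formal subscheme. The obstructions in Lemma~\ref{L:formal} thus do occur on projective manifolds, in all of these directions at once.
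\end{remark}

\end{document}
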